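\documentclass[reqno,12pt,centertags]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bfi}{{\bf i}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Op}{\operatorname{Op}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
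\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove that every compact Riemannian surface with nonempty boundary has Dirichlet and Neumann eigenfunctions with arbitrarily many nodal domains. For such surfaces this answers a question of T.~Hoffmann-Ostenhof. Unless the surface is a round hemisphere, in every orthonormal eigenbasis a positive proportion of the eigenfunctions $u_k$ have at least $ck^{1/4}/\log^2k$ nodal domains. For the Dirichlet Laplacian on a bounded, finitely connected planar domain with boundary of finite length, at most $Cmk^{3/4}\log^2k$ of the first $k$ eigenfunctions have $m$ or fewer nodal domains. No assumption is made on the billiard dynamics. The proofs rest on a lower bound for the $L^1$ norm of the boundary trace of an eigenfunction.
\end{abstract}

\title[Nodal counts]{Nodal counts for Laplacians on surfaces via boundary traces}
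\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the number $\nu_k$ of nodal domains of the $k$-th eigenfunction of the Laplacian in two dimensions. Courant's theorem gives $\nu_k\le k$. No growing lower bound holds for all eigenfunctions: A.~Stern found arbitrarily high eigenfunctions of the square with just two nodal domains, see \cite{BH}. T.~Hoffmann-Ostenhof \cite{HO} asked whether there is always \emph{some} sequence of eigenfunctions whose nodal count tends to infinity. To our knowledge this has been open even for smooth bounded planar domains. Our goal is to answer the question for all compact surfaces with boundary and for a large class of rough planar domains, and to do so with a power rate of growth.

Earlier positive results require additional structure, such as separation of variables, arithmetic, or ergodicity. A.~Ghosh, A.~Reznikov and P.~Sarnak \cite{GRS} obtained a power lower bound for Hecke--Maass forms under the Lindel\"of hypothesis, and J.~Jung \cite{Ju} proved an unconditional one for almost all such forms. S.~Jang and J.~Jung \cite{JJ} showed that $\nu_k\to\infty$ on arithmetic triangles. J.~Jung and S.~Zelditch proved that $\nu_k\to\infty$ along a sequence of density one on negatively curved surfaces with a reflection symmetry \cite{JZ1} and on nonpositively curved surfaces with concave boundary \cite{JZ2}. In the first of these settings S.~Zelditch \cite{Ze} obtained a lower bound by a power of $\log k$. H.~Hezari \cite{He} extended the qualitative statement to ergodic billiards.

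Our point of view is that of boundary triplets, in which an eigenfunction is studied through its boundary trace. G.~Cox, C.~Jones and J.~Marzuola \cite{CJM} expressed the nodal deficiency $k-\nu_k$ as the Morse index of a Dirichlet-to-Neumann operator. Motivated in part by that formula, Y.~Latushkin and S.~Sukhtaiev \cite{LS} computed the variations of eigenvalues of self-adjoint extensions as quadratic forms in the trace. We use an identity of the same kind: the squared norm of an eigenfunction is the quadratic form of the derivative of a Weyl function, evaluated on the trace. In the plane the relevant Weyl function is the single layer operator, and its derivative has a \emph{bounded} kernel. For every normalized Dirichlet eigenfunction with eigenvalue $\lambda$ this gives
\begin{equation}\label{intro}
\|\partial_nu\|_{L^1(\partial\Omega)}^2\ge c\,\lambda^{3/4}.
\end{equation}
This may be compared with the $L^2$ bounds of A.~Hassell and T.~Tao \cite{HT}, and with the uncertainty principle of D.~Donoho and P.~Stark \cite{DS}.

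The general scheme of the proof comes from \cite{GRS,JZ1,JZ2}. If the $L^1$ norm of the trace is much larger than its integrals over arcs, then the trace changes sign often, and Euler's inequality converts sign changes into nodal domains. We replace the ergodic and arithmetic input of those papers by \eqref{intro}, and we control all arcs at once by the classical dyadic argument of Rademacher and Menshov. On a curved surface a version of \eqref{intro} holds for a positive proportion of eigenfunctions as soon as a single geodesic chord has non-conjugate endpoints. Only the hemisphere has no such chord. This last fact is close to a theorem of V.~Bangert \cite{Ba}, and our proof of it ends with an argument of L.~Green \cite{Gr}.

The results are arranged as follows. Lemmas \ref{top} and \ref{count} contain the topological and the combinatorial step, and Proposition \ref{flux} proves \eqref{intro} for an arbitrary bounded planar open set. Theorem \ref{plane} treats finitely connected planar domains whose boundary has Minkowski dimension less than $3/2$. When the boundary has finite length, it gives $\nu_k\ge k^{1/4}/\log^3k$ along a set of density one. Theorem \ref{surf} treats smooth Riemannian surfaces with Dirichlet, Neumann or Robin conditions. Together with the rigidity statement in Proposition \ref{rigid} it yields Theorem \ref{main}, the answer to Hoffmann-Ostenhof's question for surfaces with boundary. Corollary \ref{closed} extends the answer to closed surfaces with a reflection symmetry.

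\section{Nodal counts}

All eigenfunctions below are real. For a compact connected smooth surface $M$ with nonempty boundary, $M^\circ$ denotes its interior. The nodal domains of $u\in C(M^\circ)$ are the components of $\{u\ne0\}$. A point of $\partial M$ is \emph{accessible} from an open set $G\subset M^\circ$ if it is the endpoint of a path that otherwise lies in $G$. We cut each boundary circle at one point, place the resulting intervals end to end, and call a subinterval an \emph{arc}. The total variation of a measure $\mu$ is denoted by $\|\mu\|$. The lower density of a set $\cG$ of positive integers is $\liminf_{k\to\infty}k^{-1}\#(\cG\cap[1,k])$.

The first lemma is a form of the Euler inequality used in \cite{GRS,JZ1,JZ2}. It requires no regularity of the nodal set.

\begin{lemma}\label{top}
Let $u\in C(M^\circ)$ have $\nu$ nodal domains, $1\le\nu<\infty$. Let $\mu=\mu_+-\mu_-$ be the Jordan decomposition of a finite non-atomic signed measure on $\partial M$, and suppose that $\mu_\pm$ is carried by points accessible from $\{\pm u>0\}$. Then $\partial M$ can be divided into at most $C\nu$ arcs on each of which $\mu$ has one sign. The constant $C$ depends only on the topology of $M$.
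\end{lemma}

\begin{proof}
Choose disjoint sets $A_\pm$ that carry $\mu_\pm$ and consist of points accessible from $\{\pm u>0\}$. Let $N\ge2$ be even, and let $x_1,\dots,x_N$ be points in cyclic order on a boundary circle $\cC$ that belong alternately to $A_+$ and $A_-$. Assign to each $x_i$ a nodal domain of the corresponding sign from which it is accessible. In each of the $p\le\nu$ domains used, choose an embedded tree that has the assigned points as leaves and otherwise lies in the domain. Such a tree is built by following each access path until it first meets the part already constructed.

The trees and the $N$ edges into which the $x_i$ divide $\cC$ form a connected graph, whose numbers of vertices and edges satisfy $V-E=p-N$. This graph is embedded in the closed surface $\widehat M$ obtained by capping the boundary circles with discs. If it has $F$ faces, then $V-E+F\ge\chi(\widehat M)$.

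One face is the cap on $\cC$. A boundary walk of any other face cannot stay in a single tree, since it would reach a leaf $x_i$ and continue along $\cC$. Nor can it use exactly one edge of $\cC$, since the two ends of that edge lie in different trees. Each edge of $\cC$ borders only one face besides the cap. Hence $F\le1+N/2$, and
\[
N\le2\big(\nu+1-\chi(\widehat M)\big).
\]

It follows that increasing sequences in $\partial M$ which alternate between $A_+$ and $A_-$ have length at most $C\nu$. Take a longest one. Between consecutive terms $x\in A_+$ and $x'\in A_-$, no point of $A_-$ precedes a point of $A_+$, so one cut separates the two sets there. The same holds with the signs reversed. No point of the opposite sign occurs before the first term or after the last. These cuts give the required division.
\end{proof}

The second lemma bounds the number of functions that have few sign changes and a large $L^1$ norm, in a family that obeys Bessel's inequality.

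\begin{lemma}\label{count}
Let $\rho$ be a finite non-atomic positive measure on $\partial M$, and let $\mu_j$, $j\in\cJ$, be a finite family of signed measures. Suppose that for some $a,b,A>0$, all $j\in\cJ$, and all Borel sets $I\subset\partial M$,
\[
\|\mu_j\|\ge a,\qquad |\mu_j(I)|\le b\rho(I),\qquad \sum_{j\in\cJ}\mu_j(I)^2\le A\rho(I).
\]
Suppose also that for each $j$ the boundary can be divided into at most $n$ arcs on each of which $\mu_j$ has one sign. If $L\ge1$ is an integer with $2^L\ge4nb\|\rho\|/a$, then
\begin{equation}\label{counteq}
\#\cJ\le8nL^2A\|\rho\|a^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
By repeated bisection, construct nested divisions $\mathcal D_1,\dots,\mathcal D_L$ of $\partial M$, where $\mathcal D_l$ consists of $2^l$ arcs of equal $\rho$-measure. Every arc is a disjoint union of at most two members of each $\mathcal D_l$ and two leftover arcs of measure at most $2^{-L}\|\rho\|$. Apply this to the arcs on which $\mu_j$ has one sign. The Cauchy--Schwarz inequality gives
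\[
a\le\|\mu_j\|\le\sum_{l=1}^L\Big(2n\sum_{Q\in\mathcal D_l}\mu_j(Q)^2\Big)^{1/2}+2nb\,2^{-L}\|\rho\|.
\]
The last term is at most $a/2$. Therefore $a^2/4\le2nL\sum_{l}\sum_{Q\in\mathcal D_l}\mu_j(Q)^2$, and summation over $j$ yields \eqref{counteq}.
\end{proof}

We turn to planar domains. For a bounded open set $G\subset\bbR^2$, let $\omega_G^x$ be its harmonic measure at $x\in G$. Being the exit distribution of Brownian motion, it is carried by points accessible from $G$. Suppose that $v\in H^1_0(G)$ and $-\Delta v=g\in L^1(G)$ in $G$. Extending both functions by zero, we have
\begin{equation}\label{bal}
\Delta v+g=\int_G g(x)\,\omega_G^x\,dx\quad\text{in }\mathcal D'(\bbR^2).
\end{equation}
Indeed, let $f\in C_c^\infty(\bbR^2)$ and $\tilde f(x)=\int f\,d\omega_G^x$. Then $\tilde f$ is harmonic and $f-\tilde f\in H^1_0(G)\cap L^\infty(G)$. Thus $\int\nabla v\cdot\nabla f=\int\nabla v\cdot\nabla(f-\tilde f)=\int g(f-\tilde f)$, which is \eqref{bal}.

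In particular, if $u$ is a Dirichlet eigenfunction on $\Omega$ with eigenvalue $\lambda$, extended by zero, then $\sigma:=(\Delta+\lambda)u$ is a finite signed measure on $\partial\Omega$. When $\partial\Omega$ is smooth, $\sigma=\partial_nu\,ds$, where $n$ is the inward normal.

\begin{proposition}\label{flux}
There is an absolute constant $c>0$ with the following property. If $\Omega\subset\bbR^2$ is bounded and open, and $u$ is a Dirichlet eigenfunction with eigenvalue $\lambda$ and $\|u\|_{L^2}=1$, then
\begin{equation}\label{fluxeq}
\|\sigma\|^2\ge c\,\lambda^{3/4}(\diam\Omega)^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\widehat\sigma(\xi)=(\lambda-|\xi|^2)\widehat u(\xi)$. Let $\zeta=\lambda+\bfi\varepsilon$. By dominated convergence,
\[
\frac1{4\pi^2}\int\frac{|\widehat\sigma(\xi)|^2}{(|\xi|^2-\zeta)^2}\,d\xi
=\frac1{4\pi^2}\int\Big(\frac{|\xi|^2-\lambda}{|\xi|^2-\zeta}\Big)^2|\widehat u(\xi)|^2\,d\xi\underset{\varepsilon\downarrow0}{\longrightarrow}1.
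\]
The multiplier $(|\xi|^2-\zeta)^{-2}$ is integrable, so $(-\Delta-\zeta)^{-2}$ has a continuous kernel. In terms of $r=|x-y|$ and the Hankel functions, this kernel is
\[
\partial_\zeta\Big(\frac{\bfi}4H^{(1)}_0(\sqrt\zeta\,r)\Big)=-\frac{\bfi}{8\zeta}\,\sqrt\zeta\,r\,H_1^{(1)}(\sqrt\zeta\,r).
\]
It converges uniformly for bounded $r$ as $\varepsilon\downarrow0$. Consequently,
\begin{equation}\label{ident}
1=-\frac{\bfi}{8\lambda}\iint\sqrt\lambda\,|x-y|\,H_1^{(1)}\big(\sqrt\lambda\,|x-y|\big)\,d\sigma(x)\,d\sigma(y).
\end{equation}
Now $|tH_1^{(1)}(t)|\le C(1+t)^{1/2}$ for $t>0$, and $\sqrt\lambda\diam\Omega\ge1$ by domain monotonicity. Hence $1\le C\lambda^{-1}(\sqrt\lambda\diam\Omega)^{1/2}\|\sigma\|^2$.
\end{proof}

\begin{hypothesis}\label{hypP}
Let $\Omega\subset\bbR^2$ be a bounded connected open set whose complement has finitely many components. Assume that for some $D\in[1,3/2)$ and $C_0>0$,
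\begin{equation}\label{mink}
\big|\{x\in\Omega:\dist(x,\partial\Omega)<r\}\big|\le C_0r^{2-D},\qquad r>0.
\end{equation}
Let $\cA$ be the Dirichlet Laplacian on $\Omega$, let $\{u_j\}$ be any orthonormal eigenbasis with eigenvalues $\lambda_1\le\lambda_2\le\cdots$, and let $\nu_j$ be the number of nodal domains of $u_j$.
\end{hypothesis}

Our first main result shows that eigenfunctions with few nodal domains are rare.

\begin{theorem}\label{plane}
Assume Hypothesis \ref{hypP}. There is a constant $C=C(\Omega,D)$ such that
\begin{equation}\label{planeeq}
\#\{j\le k:\nu_j\le m\}\le Cm\,k^{(1+2D)/4}\log^2k\qquad\text{for all }k\ge2,\ m\ge1.
\end{equation}
In particular, $\nu_k\ge k^{(3-2D)/4}/\log^3k$ for all $k$ in a set of density one.
\end{theorem}

\begin{proof}
We may assume that $m\le k$. We may also assume that no component of $\bbR^2\setminus\Omega$ is a point, since filling in such points changes neither the eigenfunctions nor their nodal counts, and preserves \eqref{mink}. Then there is a conformal bijection $\Phi:M^\circ\to\Omega$, where $M\subset\bbR^2$ is compact with smooth boundary. Steps 1--3 verify the assumptions of Lemma \ref{count} on $\partial M$, and Step 4 applies it.

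{\bf Step 1.} The function $v_j=u_j\circ\Phi$ lies in $H^1_0(M^\circ)$, and
\[
-\Delta v_j=g_j:=\lambda_j|\Phi'|^2v_j\in L^1(M^\circ).
\]
Let $\mu_j=\Delta v_j+g_j$ in $\mathcal D'(\bbR^2)$. By \eqref{bal}, this is a non-atomic measure on $\partial M$, and
\begin{equation}\label{mu}
\mu_j(I)=\lambda_j\int_\Omega u_j\,\omega_I\,dx,\qquad\text{where }\omega_I(\Phi(z)):=\omega_{M^\circ}^z(I).
\end{equation}
For each of the finitely many nodal domains $G$ of $v_j$ one has $v_j|_G\in H^1_0(G)$. Applying \eqref{bal} on each $G$ and adding, we get
\[
\mu_j=\sum_G\int_Gg_j(z)\,\omega_G^z\,dz.
\]
The term indexed by $G$ has the sign of $v_j|_G$ and is carried by points accessible from $G$. Thus Lemma \ref{top} applies, and $\partial M$ splits into at most $C\nu_j$ arcs on each of which $\mu_j$ has one sign.

{\bf Step 2.} We claim that $\|\mu_j\|^2\ge c\lambda_j^{3/4}$. Let $\sigma_j=(\Delta+\lambda_j)u_j$, let $f\in C(\partial\Omega)$ with $|f|\le1$, and put $\tilde f(x)=\int f\,d\omega^x_\Omega$. The bounded harmonic function $\tilde f\circ\Phi$ is the Poisson integral of a Borel function $f^*$ on $\partial M$ with $|f^*|\le1$. By \eqref{bal} and \eqref{mu},
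\[
\int f\,d\sigma_j=\lambda_j\int_\Omega u_j\tilde f\,dx=\int f^*\,d\mu_j.
\]
Hence $\|\sigma_j\|\le\|\mu_j\|$, and the claim follows from Proposition \ref{flux}.

{\bf Step 3.} Fix $\Lambda\ge\lambda_1$ and define
\[
w_I:=\omega_I-\Lambda(\cA+\Lambda)^{-1}\omega_I,\qquad \rho(I):=\int_\Omega w_I\,dx.
\]
Then $\Delta w_I=\Lambda w_I$, and $0\le w_I\le\omega_I\le1$ by the maximum principle. So $\rho$ is a finite non-atomic positive measure. Formula \eqref{mu} becomes
\[
\mu_j(I)=(\lambda_j+\Lambda)\langle u_j,w_I\rangle_{L^2(\Omega)}.
\]
Domination by the free heat kernel gives $\|u_j\|_\infty^2\le e\lambda_j/(4\pi)\le\lambda_j$. Using this and Bessel's inequality, we obtain
\[
|\mu_j(I)|\le2\Lambda^{3/2}\rho(I)\ \text{ if }\lambda_j\le\Lambda,\qquad
\sum_{\lambda_j\le\Lambda}\mu_j(I)^2\le4\Lambda^2\|w_I\|_{L^2}^2\le4\Lambda^2\rho(I).
\]
For $r<\dist(x,\partial\Omega)$, the mean of $w_{\partial M}$ over the circle of radius $r$ about $x$ equals $I_0(\sqrt\Lambda\,r)w_{\partial M}(x)$, where $I_0$ is the modified Bessel function. This mean is at most one, so
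\[
w_{\partial M}(x)\le C\exp\big(-\tfrac12\sqrt\Lambda\dist(x,\partial\Omega)\big).
\]
By \eqref{mink}, it follows that $\|\rho\|\le C\Lambda^{D/2-1}$.

{\bf Step 4.} Since $\Omega$ contains a square, $\lambda_k\le Ck$. For $\lambda_1\le\Lambda\le\lambda_k$, apply Lemma \ref{count} to
\[
\cJ=\{j:\Lambda/2<\lambda_j\le\Lambda,\ \nu_j\le m\}
\]
with $n\le Cm$, $a^2=c\Lambda^{3/4}$, $b=2\Lambda^{3/2}$, $A=4\Lambda^2$, and $L\le C\log k$. This gives
\[
\#\cJ\le Cm\,\Lambda^{2}\Lambda^{D/2-1}\Lambda^{-3/4}\log^2k=Cm\,\Lambda^{(1+2D)/4}\log^2k.
\]
Summing over $\Lambda=2^{-l}\lambda_k$ proves \eqref{planeeq}. For the last assertion take $m=k^{(3-2D)/4}/\log^3k$ with $k$ large. The right-hand side of \eqref{planeeq} is then $Ck/\log k$.
\end{proof}

Next we consider curved surfaces, where no exact identity like \eqref{ident} is available.

\begin{hypothesis}\label{hypS}
Let $M$ be a compact connected $C^\infty$ Riemannian surface with nonempty smooth boundary and inward normal $n$. Let $\cA$ be the realization of $-\Delta$ with the Dirichlet condition, or with the Robin condition $\partial_nu=\Theta u$, where $\Theta\in C^\infty(\partial M;\bbR)$. The Neumann condition is the case $\Theta=0$. Let $\{u_j\}$ be any orthonormal eigenbasis with eigenvalues $\lambda_1\le\lambda_2\le\cdots$ and nodal counts $\nu_j$. For $\lambda_j\ge1$ define the boundary trace by
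\[
\phi_j:=\lambda_j^{-1/2}\partial_nu_j\ \text{ (Dirichlet)},\qquad \phi_j:=u_j|_{\partial M}\ \text{ (Robin)}.
\]
\end{hypothesis}

We embed $M$ isometrically in a closed surface $\widetilde M$ and identify vectors with covectors. Let $\varphi^t$ be the Hamiltonian flow of $\frac12(|\xi|^2-1)$ on $T^*\widetilde M$. On the unit sphere bundle $S\widetilde M$ it is the geodesic flow.

A \emph{chord} is a geodesic segment that meets $\partial M$ transversally at both ends and otherwise lies in $M^\circ$. Let $\cT\subset SM^\circ$ be the set of unit vectors tangent to a chord whose endpoints are not conjugate along it. This set is open. We write $\fm$ for the Liouville probability measure on $SM$.

Below we use standard semiclassical analysis, see \cite{Zw}: the quantization $\Op_h$, Egorov's theorem, and the fact that a microlocalized propagator is a Fourier integral operator associated with the Hamiltonian flow. The following is a microlocal version of Proposition \ref{flux}.

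\begin{proposition}\label{micro}
Assume Hypothesis \ref{hypS}. Every $z\in\cT$ has a neighborhood $\cV\subset T^*M^\circ$ such that, for each $\beta\in C_c^\infty(\cV)$ and with $h=\lambda_j^{-1/2}$,
\begin{equation}\label{microeq}
\|\Op_h(\beta)u_j\|_{L^2}^2\le C_\beta\,h^{-1/2}\|\phi_j\|_{L^1(\partial M)}^2+\cO(h^\infty).
\end{equation}
\end{proposition}

\begin{proof}
We represent $\Op_h(\beta)u_j$ twice, once through the trace at each end of the chord, and take the scalar product of the two representations.

Write $u=u_j$, extended by zero, and $\phi=\phi_j$. On $\widetilde M$ set
\[
B=\Op_h(\beta),\qquad P=\tfrac12(-h^2\Delta-1),\qquad U(t)=e^{-\bfi tP/h}.
\]
By Green's formula, for $f\in C^\infty(\widetilde M)$,
\begin{equation}\label{source}
\int(Pu)f=-\frac h2\int_{\partial M}\phi f\,ds
\qquad\text{or}\qquad
\int(Pu)f=\frac h2\int_{\partial M}\phi\,(h\partial_nf-h\Theta f)\,ds
\end{equation}
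in the Dirichlet and the Robin case, respectively.

Let the chord through $z$ correspond to the times $-t_-\le t\le t_+$, and let $x_-$, $x_+$ be its endpoints. By transversality we can choose $T_\pm>t_\pm$ so that the geodesic lies outside $M$ for $t\in[-T_-,-t_-)\cup(t_+,T_+]$. If $\cV$ is small, then $\varphi^{-T_-}(\cV)$ and $\varphi^{T_+}(\cV)$ lie over $\widetilde M\setminus M$, where $u=0$. By Egorov's theorem, $BU(T_-)u$ and $BU(-T_+)u$ are $\cO(h^\infty)$. Duhamel's formula therefore gives
\[
Bu=\frac{\bfi}h\int_0^{T_-}BU(t)Pu\,dt+\cO(h^\infty)
=-\frac{\bfi}h\int_0^{T_+}BU(-t')Pu\,dt'+\cO(h^\infty).
\]
Hence
\begin{equation}\label{pair}
\|Bu\|^2=-h^{-2}\langle\cK Pu,Pu\rangle+\cO(h^\infty),\qquad
\cK:=\int_0^{T_+}\!\!\int_0^{T_-}U(t')B^*BU(t)\,dt\,dt'.
\end{equation}
In view of \eqref{source} and \eqref{pair}, it suffices to prove that the kernel of $\cK$ satisfies
\begin{equation}\label{kern}
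\big|(h\partial_x)^\alpha(h\partial_y)^{\alpha'}\cK(x,y)\big|\le Ch^{-1/2},\qquad x,y\in\partial M,\quad|\alpha|,|\alpha'|\le1.
\end{equation}

The kernel of $U(t')B^*BU(t)$ is a Lagrangian distribution in $(t,t',x,y)$. It is $\cO(h^\infty)$, with all derivatives, away from the set where $x$ and $y$ are the base points of $\varphi^{t'}(z')$ and $\varphi^{-t}(z')$ for some $z'\in\operatorname{supp}\beta$. For $x,y\in\partial M$ and small $\cV$, this confines $(t,t',x,y)$ to a small neighborhood of $(t_-,t_+,x_+,x_-)$.

Since $x_-$ and $x_+$ are not conjugate along the chord, the Lagrangian is there a graph over the variables $(t,t',x,y)$. Let $r(x,y)$ be the length of the geodesic from $y$ to $x$ that is close to the chord. The kernel then has the WKB form
\[
h^{-1}e^{\bfi\Psi/h}\,\mathfrak a(t,t',x,y;h),\qquad
\Psi=\frac{r(x,y)^2}{2(t+t')}+\frac{t+t'}2,
\]
where $\mathfrak a$ and its derivatives are bounded uniformly in $h$. The operators $h\partial_x$ and $h\partial_y$ preserve this form. Finally, $\partial_t^2\Psi=r^2(t+t')^{-3}$ is bounded below by a positive constant. By van der Corput's lemma the integration in $t$ gains a factor $h^{1/2}$, which proves \eqref{kern}.
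\end{proof}

\begin{theorem}\label{surf}
Assume Hypothesis \ref{hypS}. For every $\delta<\fm(\cT)$ there is $c>0$ such that the set
\[
\{k\ge2:\ \nu_k\ge ck^{1/4}/\log^2k\}
\]
has lower density at least $\delta$.
\end{theorem}

\begin{proof}
We use Weyl's law $\lambda_k\sim4\pi k/|M|$ and its interior local form: for $\beta\in C_c^\infty(T^*M^\circ)$ and $h_j=\lambda_j^{-1/2}$,
\begin{equation}\label{weyl}
\lim_{k\to\infty}\frac1k\sum_{j\le k,\ \lambda_j\ge1}\|\Op_{h_j}(\beta)u_j\|^2=\int_{SM}|\beta|^2\,d\fm.
\end{equation}
See \cite{ZZ}. By finite speed of propagation, \eqref{weyl} does not depend on the boundary condition.

Choose $\varepsilon>0$ with $\delta<\fm(\cT)-3\varepsilon$. By a partition of unity there are finitely many real symbols $\beta_i$ satisfying \eqref{microeq} such that
\[
\sum_i\beta_i^2\le1,\qquad \sum_i\int_{SM}\beta_i^2\,d\fm>\fm(\cT)-\varepsilon.
\]
The numbers $y_j=\sum_i\|\Op_{h_j}(\beta_i)u_j\|^2$ are at most $1+o(1)$. By \eqref{weyl}, the set $\cG=\{j:y_j\ge\varepsilon\}$ therefore has lower density at least $\fm(\cT)-2\varepsilon$. After discarding finitely many indices, Proposition \ref{micro} gives
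\[
\|\phi_j\|_{L^1}^2\ge c_1\lambda_j^{-1/4},\qquad j\in\cG.
\]

We apply Lemma \ref{count} with $\rho=ds$ and $\mu_j=\phi_j\,ds$, for $\Lambda/2<\lambda_j\le\Lambda$. A point where $\pm\phi_j>0$ is accessible from $\{\pm u_j>0\}$ along the normal, so Lemma \ref{top} bounds the number of arcs by $C\nu_j$. Elliptic regularity and Sobolev embedding give $\|\phi_j\|_\infty\le C\Lambda^2$.

For the Bessel bound we use the trace inequality $\|f\|_{L^2(\partial M)}^2\le C\|f\|_{L^2}\|f\|_{H^1}$. Apply it to $\sum a_ju_j$ in the Robin case, and to the gradient of $\sum a_j\lambda_j^{-1/2}u_j$ in the Dirichlet case. In both cases
\[
\Big\|\sum a_j\phi_j\Big\|^2_{L^2(\partial M)}\le C\Lambda^{1/2}\sum a_j^2.
\]
By duality, $\sum_j\mu_j(I)^2\le C\Lambda^{1/2}\rho(I)$.

Summing \eqref{counteq} over dyadic $\Lambda$, we obtain for $1\le m\le k$
\[
\#\{j\in\cG:\ j\le k,\ \nu_j\le m\}\le C_1m\,k^{3/4}\log^2k.
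\]
Take $m=ck^{1/4}/\log^2k$ with $c=\varepsilon/C_1$. For large $k$, at most $\varepsilon k$ indices $j\le k$ in $\cG$ satisfy $\nu_j<cj^{1/4}/\log^2j$. This proves the theorem.
\end{proof}

Since $\cT$ is open, $\fm(\cT)>0$ unless $\cT$ is empty. We now determine when that happens. The reader may compare \cite{Ba}; the comparison argument in Step 4 is that of \cite{Gr}.

\begin{proposition}\label{rigid}
If the endpoints of every chord of $M$ are conjugate along it, then $M$ is isometric to a round hemisphere.
\end{proposition}

\begin{proof}
Parametrize inward unit vectors at the boundary by $z=(s,\xi)\in\partial M\times(-1,1)$, where $s$ is arclength and $\xi$ is the tangential component. Let $\ell(z)\in(0,\infty]$ be the first time at which the geodesic returns to $\partial M$. The function $\ell$ is lower semicontinuous.

Let $\cU$ be the open set of those $z$ that generate a chord. It has full measure, because the Liouville measure is finite and the geodesics tangent to $\partial M$ form a one-parameter family. On $\cU$ the function $\ell$ and the coordinates $(s_1,\xi_1)$ of the terminal vector are smooth. The first variation formula gives
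\begin{equation}\label{var}
d\ell=\xi_1\,ds_1-\xi\,ds,\qquad d\xi_1\wedge ds_1=d\xi\wedge ds.
\end{equation}
Let $K$ be the Gauss curvature, and let $J(z,t)$ solve $J''+KJ=0$ along the geodesic with $J(z,0)=0$, $J'(z,0)=1$. By assumption, $J(z,\ell(z))=0$ on $\cU$.

{\bf Step 1.} \emph{If $\ell(z_0)<\infty$, then $z_0\in\cU$.}
Suppose instead that the geodesic arrives tangentially. The map $(z,t)\mapsto\varphi^t(z)$ is a local diffeomorphism into $S\widetilde M$. So there are open sets of vectors $z$, arbitrarily close to $z_0$, whose geodesics lie outside $M$ at times arbitrarily close to $\ell(z_0)$. Since $\cU$ is dense and $\ell$ is lower semicontinuous, we find $z_i\in\cU$ with $z_i\to z_0$ and $\ell(z_i)\to\ell(z_0)$.

It follows that $J(z_0,\ell(z_0))=0$. Zeros of $J$ in $t$ are simple, so near this point the zero set of $J$ is a smooth graph $t=\tau(z)$. For large $i$ we have $\ell=\tau$ near $z_i$. Hence the differentials of $z\mapsto\varphi^{\ell(z)}(z)$ at $z_i$ are bounded. Write $\xi_1=\cos\theta_1$. Then
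\[
d\xi_1\wedge ds_1=-\sin\theta_1\,d\theta_1\wedge ds_1\longrightarrow0\quad\text{at }z_i,
\]
which contradicts \eqref{var}.

{\bf Step 2.} \emph{We have $\cU=\partial M\times(-1,1)$, the function $\ell$ is locally constant, and $s_1=f(s)$, $\xi_1=\xi/f'(s)$ with $f'=\pm1$.}
Conjugacy and transversality give $\partial_\xi s_1=\partial_\xi\ell=0$ on $\cU$. By semicontinuity and Step 1, a limit of points of $\cU$ along which $\ell$ is constant lies in $\cU$. Thus $\cU=\cS\times(-1,1)$ for a dense open set $\cS\subset\partial M$, and $\ell=\ell(s)$, $s_1=f(s)$.

Reversing chords shows that $f(s)\in\cS$, that $f(f(s))=s$, and that $\xi\mapsto\xi_1$ maps $(-1,1)$ onto itself. By \eqref{var} this map is affine:
\[
\xi_1f'(s)=\xi+\ell'(s).
\]
Hence $\ell'=0$ and $f'=\pm1$. By the same limit argument, each component of $\cS$ is closed, so $\cS=\partial M$.

{\bf Step 3.} \emph{The boundary is geodesic and $M$ is a disc.}
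Let $\kappa$ be the geodesic curvature of $\partial M$, positive at strictly convex points. At such a point $\ell\to0$ as $\xi\to1$. Therefore $\kappa\le0$.

Let $\Sigma$ be the set of unit vectors based on $\partial M$, and let $\vartheta:\Sigma\to\bbR$ be the inward normal component. By Step 2 and continuity, $\varphi^\ell$ maps $\{\vartheta\ge0\}$ into $\Sigma$, and $\vartheta\circ\varphi^\ell=-\vartheta$ there. Where $\vartheta=0$, the generator $X$ of the flow is tangent to $\Sigma$ and $X\vartheta=-\kappa$. Since $\ell$ is locally constant, $\varphi^\ell$ preserves $X$. Hence $\kappa(f(s))=-\kappa(s)$, and so $\kappa=0$.

Fix a boundary circle $\cC$ and rescale the metric so that $\ell=\pi$ on $\cC$. The flow embeds $\cC\times(-1,1)\times(0,\pi)$ as an open subset of $SM^\circ$. This subset is also relatively closed, because for $|\xi|=1$ or $t\in\{0,\pi\}$ the vector $\varphi^t(s,\xi)$ is based on $\partial M$. It is therefore all of $SM^\circ$, and $\pi_1(SM^\circ)=\mathbb Z$. The exact sequence
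\[
1\to\mathbb Z\to\pi_1(SM^\circ)\to\pi_1(M)\to1
\]
shows that the free group $\pi_1(M)$ is finite. Thus $M$ is a disc.

{\bf Step 4.} \emph{We have $K=1$.}
Letting $\xi\to\pm1$ gives $f(s)=s\pm\pi$ modulo $|\partial M|$. Hence $|\partial M|\le2\pi$.

For $\xi=1$ the function $J$ is nonnegative on $[0,\pi]$, since nearby chords lie in $M$. It is then positive on $(0,\pi)$. As zeros are simple and $J(z,\pi)=0$ for all $z$, the same holds on every chord. Since $\kappa=0$, Step 2 shows that the transfer matrix of $y''+Ky=0$ over $[0,\pi]$ is diagonal with entries $\pm1$. Its determinant is one and $J'(z,\pi)<0$, so it equals $-I$.

By Sturm's oscillation theory, zero is therefore the lowest antiperiodic eigenvalue of $-d^2/dt^2-K$ on $[0,\pi]$. Using $\sin t$ and $\cos t$ as trial functions and adding, we find that $\int_0^\pi K\,dt\le\pi$ on every chord, with equality only if $K=1$ on it. The Gauss--Bonnet and Santal\'o formulas now give
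\[
4\pi^2=2\pi\int_MK=\int_{\partial M}\int_{-1}^1\int_0^\pi K\,dt\,d\xi\,ds\le2\pi|\partial M|\le4\pi^2.
\]
Hence $K=1$. A disc of curvature one with geodesic boundary is a hemisphere, as one sees by doubling.
\end{proof}

We can now state the main result for surfaces.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hypS}. If $M$ is not a round hemisphere, then there is $c>0$ such that
\begin{equation}\label{maineq}
\nu_k\ge c\,\frac{k^{1/4}}{\log^2k}
\end{equation}
for all $k$ in a set of positive lower density. On a round hemisphere with the Dirichlet or Neumann condition, the same holds for the basis obtained by separation of variables. In particular, every compact Riemannian surface with nonempty smooth boundary has Dirichlet and Neumann eigenfunctions with arbitrarily many nodal domains.
\end{theorem}

\begin{proof}
If $M$ is not a hemisphere, then $\fm(\cT)>0$ by Proposition \ref{rigid}, and Theorem \ref{surf} applies. On the hemisphere, a separated spherical harmonic of degree $l$ and order $q$ has at least $2|q|$ nodal domains, and its index $k$ is comparable to $l^2$. A positive proportion of these functions have $|q|\ge l/2$.
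\end{proof}

\begin{corollary}\label{closed}
Let $N$ be a closed connected oriented Riemannian surface that admits an orientation-reversing isometric involution with a fixed point. Then $N$ has an orthonormal eigenbasis for which \eqref{maineq} holds on a set of positive lower density.
\end{corollary}

\begin{proof}
The quotient $M$ of $N$ by the involution is a compact surface with nonempty geodesic boundary. Its Dirichlet and Neumann eigenfunctions lift to the odd and even eigenfunctions of $N$, and lifting does not decrease the nodal count. By Weyl's law each family has density $1/2$ in the spectrum of $N$. Now apply Theorem \ref{main}.
\end{proof}

\begin{example}[Planar domains]
Hypothesis \ref{hypP} holds with $D=1$ for every bounded, finitely connected domain whose boundary has finite length. This includes polygons, Lipschitz domains, and domains with finitely many cusps or slits. For all of them, at most $\cO(k^{3/4}\log^2k)$ of the first $k$ Dirichlet eigenfunctions have nodal count below a fixed bound. The Koch snowflake is covered with $D=\log4/\log3$. If $\Omega$ is smooth, then $\fm(\cT)=1$. Theorem \ref{surf} then gives $\nu_k\ge k^{1/4}/\log^3k$ on a set of density one for the Neumann and Robin conditions as well.
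\end{example}

\begin{example}[Nonpositive curvature]
Suppose that $K\le0$ and that almost every geodesic reaches $\partial M$, as happens when the billiard flow is ergodic. There are no conjugate points, so $\fm(\cT)=1$, and again $\nu_k\ge k^{1/4}/\log^3k$ on a set of density one. For the smooth surfaces considered in \cite{JZ1,JZ2,Ze}, this replaces qualitative or logarithmic growth by a power of $k$.
\end{example}

\begin{remark}
We do not expect the exponent $1/4$ to be optimal. The statistics of \cite{BGS} predict that a typical eigenfunction has on the order of $k$ nodal domains and $k^{1/2}$ boundary zeros. The method also needs a boundary or a curve of symmetry, so closed surfaces without symmetry are not covered. Lemma \ref{top} is special to two dimensions. Indeed, by \cite{JZ3} there are closed three-manifolds on which a density one sequence of eigenfunctions has exactly two nodal domains each.
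\end{remark}

\begin{thebibliography}{99}

\bibitem{Ba} V.~Bangert, \emph{Manifolds with geodesic chords of constant length}, Math. Ann., 265 (1983), pp.~273--281.

\bibitem{BH} P.~B\'erard and B.~Helffer, \emph{Dirichlet eigenfunctions of the square membrane: Courant's property, and A.~Stern's and \AA.~Pleijel's analyses}, in Analysis and Geometry, Springer Proc. Math. Stat. 127, 2015, pp.~69--114.

\bibitem{BGS} G.~Blum, S.~Gnutzmann, and U.~Smilansky, \emph{Nodal domains statistics: a criterion for quantum chaos}, Phys. Rev. Lett., 88 (2002), 114101.

\bibitem{CJM} G.~Cox, C.~K.~R.~T. Jones, and J.~L. Marzuola, \emph{Manifold decompositions and indices of Schr\"odinger operators}, Indiana Univ. Math. J., 66 (2017), pp.~1573--1602.

\bibitem{DS} D.~L. Donoho and P.~B. Stark, \emph{Uncertainty principles and signal recovery}, SIAM J. Appl. Math., 49 (1989), pp.~906--931.

\bibitem{GRS} A.~Ghosh, A.~Reznikov, and P.~Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal., 23 (2013), pp.~1515--1568.

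\bibitem{Gr} L.~W. Green, \emph{Auf Wiedersehensfl\"achen}, Ann. of Math., 78 (1963), pp.~289--299.

\bibitem{HT} A.~Hassell and T.~Tao, \emph{Upper and lower bounds for normal derivatives of Dirichlet eigenfunctions}, Math. Res. Lett., 9 (2002), pp.~289--305.

\bibitem{He} H.~Hezari, \emph{Quantum ergodicity and $L^p$ norms of restrictions of eigenfunctions}, Comm. Math. Phys., 357 (2018), pp.~1157--1177.

\bibitem{HO} T.~Hoffmann-Ostenhof, contribution to the problem section, in Geometric Aspects of Spectral Theory, Oberwolfach Report 33/2012.

\bibitem{JJ} S.~U. Jang and J.~Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc., 31 (2018), pp.~303--318.

\bibitem{Ju} J.~Jung, \emph{Quantitative quantum ergodicity and the nodal domains of Hecke--Maass cusp forms}, Comm. Math. Phys., 348 (2016), pp.~603--653.

\bibitem{JZ1} J.~Jung and S.~Zelditch, \emph{Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution}, J. Differential Geom., 102 (2016), pp.~37--66.

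\bibitem{JZ2} J.~Jung and S.~Zelditch, \emph{Number of nodal domains of eigenfunctions on non-positively curved surfaces with concave boundary}, Math. Ann., 364 (2016), pp.~813--840.

\bibitem{JZ3} J.~Jung and S.~Zelditch, \emph{Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza--Klein 3-folds}, Ann. Inst. Fourier, 70 (2020), pp.~971--1027.

\bibitem{LS} Y.~Latushkin and S.~Sukhtaiev, \emph{Resolvent expansions for self-adjoint operators via boundary triplets}, Bull. Lond. Math. Soc., 54 (2022), pp.~2469--2491.

\bibitem{Ze} S.~Zelditch, \emph{Logarithmic lower bound on the number of nodal domains}, J. Spectr. Theory, 6 (2016), pp.~1047--1086.

\bibitem{ZZ} S.~Zelditch and M.~Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys., 175 (1996), pp.~673--682.

\bibitem{Zw} M.~Zworski, \emph{Semiclassical Analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., Providence, RI, 2012.

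\end{thebibliography}

\end{document}
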